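\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vk}{\varkappa}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[Blow-up for the defocusing cubic NLW in $\R^{1+5}$]{Finite time blow-up for the complex-valued defocusing energy-supercritical cubic wave equation in $\R^{1+5}$}
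\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic wave equation in dimension $d=5$ has complex-valued solutions which blow up in finite time from smooth, compactly supported data. This is the lowest dimension in which blow-up is possible. The singularity is produced by an infinite sequence of resonant collisions of wave beams, each of which nearly doubles the frequency. We construct this cascade up to an error that is flat at the singular point, and cancel the error by the cubic interaction of very small waves of much higher frequency.
\end{abstract}
\maketitle

\section{Introduction}

We study the initial value problem
\begin{align*}
(NLW)\quad\left\lbrace\begin{array}{rl}u_{tt}-\Delta u+|u|^2u&=0,\\
(u(0),u_t(0))&=(u_0,u_1),\end{array}\right.
\end{align*}
for $u:I\times\R^d\to\mathbb C$. The scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ preserves the equation and the norm of the data in $\dot H^{s_c}\times\dot H^{s_c-1}$, where $s_c=\frac{d-2}2$. The conserved energy
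\begin{align*}
E=\int_{\R^d}\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx
\end{align*}
lies at regularity $1$. For $d\le4$ smooth solutions are global \cite{Jorgens,Grillakis,ShatahStruwe}; the proofs apply to real and complex solutions alike. Dimension five is the first energy-supercritical dimension.

Following work of Kenig and Merle \cite{KM} and of Killip and Visan \cite{KV} in three dimensions, Bulut proved that real solutions of (NLW) which stay bounded in the critical space are global and scatter. This was done for $d\ge6$ in \cite{Bulut1}, for $d=5$ and radial data in \cite{Bulut2}, and for $d=5$ in general in \cite{Bulut3}. The question behind these results is whether the defocusing sign alone prevents singularities. We show that for complex solutions it does not, already when $d=5$.

\begin{definition}
Let $u_0,u_1\in C_c^\infty(\R^d;\mathbb C)$, and let $u$ be the smooth solution of (NLW) with maximal interval of existence $I$. We say that $u$ \emph{blows up in finite time} if $\sup I<\infty$.
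\end{definition}

Our main result is the following. We place the singularity at the origin of space-time.

\begin{theorem}\label{main}
There exist $t_0,c>0$ and a complex-valued solution $u$ of $u_{tt}-\Delta u+|u|^2u=0$, smooth up to the boundary on
\begin{align*}
K=\{(t,x)\in\R\times\R^5:\ -t_0\le t<0,\ |x|\le|t|\},
\end{align*}
such that $\|u(t_n)\|_{L^5(|x|\le|t_n|)}\ge|t_n|^{-c}$ along a sequence $t_n\uparrow0$.
\end{theorem}

The space $L^5(\R^5)$ is scale invariant and contains $\dot H^{3/2}(\R^5)$. Thus the bound assumed in \cite{Bulut2,Bulut3} fails in the cone by a power of $|t|$.

\begin{corollary}\label{cor}
There exist data in $C_c^\infty(\R^d;\mathbb C)$ for which the solution of (NLW) blows up in finite time if and only if $d\ge5$.
\end{corollary}

Indeed, for $d\ge5$ regard $u$ as independent of $x_6,\dots,x_d$, and extend its data at time $-t_0$ from the ball $|x|\le t_0$ to test functions. By finite speed of propagation, a global smooth solution with these data would equal $u$ in the cone, where $u$ is unbounded.

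We now describe earlier blow-up results. Tao \cite{Tao} obtained blow-up for defocusing systems with a specially designed potential. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} treated the defocusing Schr\"odinger equation by means of imploding solutions of the Euler equations. For the complex wave equation with nonlinearity $|u|^{p-1}u$, $p$ odd, this mechanism was implemented by Shao, Wei and Zhang \cite{SWZ1} ($d=4$, $p\ge29$ and $d\ge5$, $p\ge17$) and by Buckmaster and Chen \cite{BC} ($d=4$, $p=7$). Real solutions were recently constructed in \cite{SWZ2} for $d\ge4$ and large $p$, and, with computer assistance, by Cadiot, Ionescu and Palasek \cite{CIP}. The last paper is the closest to ours: it treats the cubic equation for $d\ge9$. The radial Euler profiles require $d-1>\ell+\sqrt\ell$ with $\ell=1+\frac4{p-1}$ (see \cite[Section 1]{SWZ2}), so they are not available for $(d,p)=(5,3)$.

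\begin{remark}
Our solutions are neither real nor radial, and we do not settle the real-valued problem in dimension five. Complex values are used in an essential way: a real beam resonates with all its odd harmonics, whereas a complex beam has none.
\end{remark}

We next outline the proof, which uses neither a self-similar profile nor numerical computation. At distance about $2^{-n}$ from the singular point, the solution consists of three beams $A_1,A_2,A_3$, contained in a thin converging shell just inside the light cone. Each pair of beams undergoes a resonant interaction
\begin{align*}
A_{j'}+A_{j''}\longrightarrow B_j+C_j,\qquad\{j,j',j''\}=\{1,2,3\}.
\end{align*}
The beams $C_j$ and the remains of the $A_j$ leave the cone. The beams $B_j$ have almost twice the frequency and form the next generation. In dimension five it suffices to pass on, in geometric mean, slightly more than half of the energy at each step.

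We give the beams quadratic phases, so that each resonance occurs in a thin layer. Across the layer the relative phase of the four beams stays locked, and the exchange of energy is governed by an algebraic equation. This gives a solution up to a force that vanishes to infinite order at the singular point. Heuristically, the force supplies the exponentially small seeds from which the new beams grow.

We do not remove the force by a stability estimate. Instead we add \emph{auxiliary waves} of very high frequency, whose amplitudes $\eps_n$ are flat but much larger than the force. Two auxiliary waves and one further wave can produce any prescribed low frequency source through the cubic term. High frequency sources are perturbative. The linearized equation then has a right inverse of size roughly $\eps_n^{-2}$, and a contraction argument gives an exact solution. The auxiliary waves also act on the cascade, through a term $\cE[U]$ that we include from the start.

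Several ideas are borrowed. Transfer of energy through generations of resonant quadruples goes back to \cite{CKSTT}, and our expansions belong to multiphase nonlinear geometric optics \cite{JMR}. Amplification in a resonant layer and adiabatic frequency conversion are known in physics \cite{Rosenbluth,PoratArie}. Building a forced singularity from infinitely many oscillatory layers is the approach of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see also \cite{ABC}. Producing low frequencies from products of high frequencies is an idea of Nash \cite{Nash}.

The paper is organized as follows. Section \ref{sec_prelim} fixes the notation, the resonant frequencies and the auxiliary waves. Section \ref{sec_coll} treats one collision. In Section \ref{sec_approx} we join the collisions into an approximate solution, and in Section \ref{sec_exact} we correct it and prove Theorem \ref{main}.

\section{Preliminaries}\label{sec_prelim}

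Most objects below are sequences indexed by $n$, and statements are meant for all sufficiently large $n$. Implicit constants and the threshold for $n$ may depend on the number of derivatives taken and on the number of steps in an iteration. They do not depend on $n$ or on the sequence $(\eps_n)$ introduced below.

A sequence of functions is \emph{negligible} if it and each of its derivatives is $O(e^{-Nn})$ for every $N$. We use the following form of Borel's lemma. Suppose that $f^{(k+1)}-f^{(k)}=O(e^{-a_kn})$ in each of countably many seminorms, which may depend on $n$, where $a_k$ increases strictly to $\infty$. If $k(n)\to\infty$ slowly enough, then $f=f^{(k(n))}$ satisfies $f-f^{(k)}=O(e^{-a_kn})$ for every $k$. We call $f$ an \emph{asymptotic limit}, and define asymptotic sums in the same way. In particular, an iteration which improves differences by a fixed factor $e^{-cn}$ has a fixed point modulo negligible errors.

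Write $\Box=\partial_t^2-\Delta$, $N(u)=|u|^2u$, $N'(u)w=2|u|^2w+u^2\bar w$ and $x=(x_1,x')\in\R\times\R^4$. With $s=x_1-t$ and $q=(x_1+t)/4$ we have $\Box=-\partial_s\partial_q-\Delta_{x'}$. For $s>0$ put
\begin{align*}
\sigma=\frac1s,\qquad v=q+\frac{|x'|^2}{4s}=\frac{|x|^2-t^2}{4s},\qquad y=\frac{x'}s.
\end{align*}
The interior of the backward cone is $\{v<0\}$. A direct computation shows that, for $u=\sigma^2\varphi(\sigma,v,y)$,
\begin{align}\label{lens}
\Box u+N(u)=\sigma^4\big(\partial_\sigma\partial_v\varphi-\Delta_y\varphi+\sigma^2|\varphi|^2\varphi\big).
\end{align}

We next choose the resonant frequencies. For $m=(k,\omega,\ell)\in\R\times\R\times\R^4$ let $Q(m)=k\omega-|\ell|^2$, and call $m$ \emph{null} if $Q(m)=0$. Throughout, $\{j,j',j''\}=\{1,2,3\}$. Given $\rho,b,k_j>0$ and coplanar unit vectors $\mathbf u_j\in\R^4$, set
\begin{align*}
A_j=k_j(1,1,\mathbf u_j),\qquad B_j=k_j(b,\rho^2/b,-\rho\mathbf u_j),\qquad C_j=A_{j'}+A_{j''}-B_j.
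\end{align*}
We call these nine vectors the \emph{modes}. Let $\Lambda$ be the group generated by the $A_j$ and $B_j$. The \emph{charge} of $\sum(n_jA_j+\tilde n_jB_j)$ is $\sum(n_j+\tilde n_j)$.

\begin{lemma}\label{freq}
There are parameters with $\rho>1$ and $(\rho,b,k_1,k_2,k_3)$ arbitrarily close to $(1,2,1,1,1)$ such that:
\begin{itemize}
\item[(i)] the numbers $k_j$, $bk_j$ are linearly independent over $\mathbb Q$, and $k_{j'}+k_{j''}>bk_j$;
\item[(ii)] the null vectors of charge one in $\Lambda$ are exactly the nine modes.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a transcendental $\rho>1$ close to $1$. Let $\theta_j$ be the angle between $\mathbf u_{j'}$ and $\mathbf u_{j''}$, with $\sum\theta_j=2\pi$, and let $E=b+\rho^2/b$. The equation $Q(C_j)=0$ reads
\begin{align}\label{res}
2k_{j'}k_{j''}(1-\cos\theta_j)=k_j\big((k_{j'}+k_{j''})E+2\rho(k_{j'}\cos\theta_{j''}+k_{j''}\cos\theta_{j'})\big).
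\end{align}
It holds at the symmetric point $k_j=1$, $\theta_j=2\pi/3$, $E=\frac32+\rho$, where we take the root $b$ near $2$. There $b$ is irrational, and $b<2$ because $(2-b)(2-\rho^2/b)=(\rho-1)^2$. The linearization of \eqref{res} in $(\theta,E)$ is $\sqrt3(1-\rho)\delta\theta_j-2\delta E$, which is invertible on $\{\sum\delta\theta_j=0\}\times\R$. Hence \eqref{res} determines $\theta_j$ and $b$ as analytic functions of $k=(k_1,k_2,k_3)$ near $(1,1,1)$.

We check (ii) at the symmetric point. Put $a=\sum n_j$, $\tilde a=\sum\tilde n_j$, $\alpha=\sum n_j\mathbf u_j$ and $\beta=\sum\tilde n_j\mathbf u_j$, where $a+\tilde a=1$. Since $\rho$ is transcendental, the vector is null if and only if
\begin{align*}
|\alpha|^2=a^2+\tfrac32a\tilde a,\qquad2\alpha\cdot\beta=-a\tilde a,\qquad|\beta|^2=\tilde a^2.
\end{align*}
The Cauchy--Schwarz inequality gives $\frac34\tilde a^2(1-\tilde a^2)\ge0$. We also have $3\sum n_j^2=a^2+2|\alpha|^2$, and likewise for $\tilde n$. It follows that $\tilde a=0,1,-1$ give exactly the $A_j$, the $B_j$ and the $C_j$, respectively.

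Thus for every other combination of charge one, $Q$ is a nonzero analytic function of $k$. The function $b(k)$ is symmetric and homogeneous of degree zero, so its differential vanishes at $(1,1,1)$. Hence $\sum(n_j+b\tilde n_j)k_j$ has nonzero differential there unless all the integers vanish. We choose $k$ close to $(1,1,1)$ and outside the zero sets of these countably many functions.
\end{proof}

We fix such parameters, close enough to $(1,2,1,1,1)$ for the strict numerical inequalities below to hold. Put
\begin{align*}
\gamma=\rho^2/b^2,\qquad\lambda=b\rho^{-3/2},\qquad\mu=\rho^{-3/8}<1,\qquad v_*=\frac{\gamma(\lambda-1)}{1-\lambda\gamma}.
\end{align*}
These numbers are close to $\frac14$, $2$, $1$ and $\frac12$. A function on $\{s>0\}$ is called negligible if its restrictions to $s\sim\lambda^{-n}$ form a negligible sequence.

Finally we introduce the auxiliary waves. Let
\begin{align*}
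D_n=\lambda^{20n},\qquad W_n=\lceil D_n^5\rceil,\qquad\Omega_n=W_n^{A},
\end{align*}
where $A$ is a large constant. Exponents denoted by $C$ never depend on $A$, so $W_n^C\Omega_n^{-1/4}$ is always exponentially small. We often omit the index $n$. Label the $\nu\in\mathbb Z+\frac12$ with $|\nu|<W$ by $j(\nu)\in\{1,\dots,2W\}$, and define
\begin{gather*}
\omega_\nu=-\sgn(\nu)\big(\Omega+\Omega^{1/2}(j(\nu)+8Wj(\nu)^2)\big),\\
\kappa_\nu^\pm=\omega_\nu s+\tfrac12\nu q\pm|\omega_\nu\nu/2|^{1/2}x_2,\qquad\pi_\nu=2\omega_\nu s.
\end{gather*}
Then $e^{i\kappa_\nu^\pm}$ and $e^{i\pi_\nu}$ are free waves. Let $\mathcal K_n$ be the set of the $\kappa_\nu^\pm$. A linear function is called \emph{high} if its gradient has length $\gtrsim\Omega_n^{1/2}$ and its coefficient of $q$ is $O(W_n)$.

\begin{lemma}\label{high}
Let $\kappa,\kappa',\kappa''$ belong to sets $\mathcal K_{n'}$ with $|n'-n|\lesssim1$. Then $\kappa\pm\kappa'$, $\kappa\pm\kappa'\pm\kappa''$, $\pi_\nu$, $\pi_\nu\pm\kappa$ and $\pi_\nu\pm\kappa\pm\kappa'$ are high, with the exceptions $\kappa-\kappa=0$ and $\pi_\nu-\kappa_\nu^+-\kappa_\nu^-=-\nu q$.
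\end{lemma}

\begin{proof}
We have $\Omega_{n+1}\ge10\,\Omega_n$. So the coefficient of $s$ has size $\gtrsim\Omega$ unless all terms have the same index $n'$ and their leading parts cancel. In that case it is an integer multiple of $\Omega_{n'}^{1/2}$. The numbers $j+8Wj^2$, $1\le j\le2W$, are distinct and contain no nontrivial three-term progression, so this multiple vanishes only if all terms have the same $\nu$. The coefficient of $x_2$ then has size $\gtrsim\Omega^{1/2}$, except in the two stated cases.
\end{proof}

Let $\chi_n(s)=\chi(\lambda^ns)$ be a smooth partition of unity on $(0,\infty)$ with $\supp\chi\subset(\lambda^{-1},\lambda)$. Let $\tilde\chi_n(s)=\tilde\chi(\lambda^ns)$, where $\tilde\chi=1$ on $\supp\chi$ and $\supp\tilde\chi\subset(\lambda^{-2},\lambda^2)$.

Call $U$ \emph{tame} if it is smooth away from the origin, is supported in $\{|(t,x)|\le\min(Cs,\frac14)\}$, and satisfies $|\partial^\alpha U|\lesssim_\alpha s^{-3(1+|\alpha|)}$. Set $\cL=\Box+N'(U)$. For $\kappa=\kappa_\nu^\pm$, the function $e^{i\kappa}p+e^{-i\kappa}\bar r$ is annihilated by $\cL$ if
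\begin{align}\label{profile}
i\omega_\nu\partial_q\begin{pmatrix}p\\r\end{pmatrix}=\begin{pmatrix}\Box_\kappa+2|U|^2&U^2\\\bar U^2&\Box_\kappa+2|U|^2\end{pmatrix}\begin{pmatrix}p\\r\end{pmatrix},
\end{align}
where $\Box_\kappa=\Box-\frac{i\nu}2\partial_s\mp2i|\omega_\nu\nu/2|^{1/2}\partial_{x_2}$. We solve \eqref{profile} for bounded $q$ by Picard iteration, with data $(\tilde\chi_n,0)$ at $q=-1$. Each derivative costs at most $D$, and each step gains $W^C\Omega^{-1/2}$. Let $(p_\kappa,r_\kappa)$ be an asymptotic limit.

A sequence $(\eps_n)$ is \emph{admissible} if $0<\eps_n\le\Omega_n^{-1}$ and $\lambda^{-n}\eps_n\le\eps_{n+1}\le\eps_n$. For such a sequence define
\begin{align}\label{defE}
\cE[U]=\sum_n\eps_n^2\sum_{\kappa\in\mathcal K_n}\big(2(|p_\kappa|^2+|r_\kappa|^2)U+2p_\kappa\bar r_\kappa\bar U\big).
\end{align}
This is well defined modulo negligible functions. Its value at a point involves only the derivatives of $U$ at points with the same $(\sigma,y)$ and no larger $v$. A negligible change of $U$ there changes it negligibly.

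\section{Phase-locked collision}\label{sec_coll}

In this section we solve the transport equations which describe the $n$th collision. We first set up the geometry. Let
\begin{align*}
M=\rho^{n/2},\qquad h=M^{-1/20},\qquad\varsigma=(-1)^n,\qquad\mathcal A_n=\lambda^{-n}(\Phi M^3)^{1/2},
\end{align*}
where $\Phi=\frac45h^{-4}$ for even $n$ and $\Phi=h^{-4}$ for odd $n$. The ratio $f_*=\mathcal A_{n+1}^2/\mathcal A_n^2$ is close to $\frac5{16}$ if $\varsigma=1$, and close to $\frac15$ if $\varsigma=-1$. We use the variables $T=\lambda^{-n}\sigma$, $Y=(\lambda\gamma)^{-n}v$ and
\begin{align*}
\xi=Y+v_*-(T-1),\qquad\eta=\frac{Y+v_*-\gamma(T-1)}{\lambda\gamma},\qquad\tau=\xi+\mu\eta.
\end{align*}
By the choice of $v_*$, the variable $\eta$ of step $n$ is the variable $\xi$ of step $n+1$. We work in the region $\mathcal R=\{\frac45\le T\le\frac95,\ |\xi|\le C_0,\ |y|\le2\}$, where $C_0$ is a large constant. The symbols $\partial_\tau,\partial_\eta$ refer to the coordinates $(\tau,\eta,y)$.

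For $m=(k,\omega,\ell)$ let $L_m=k\partial_T+\omega\partial_Y$. With $c_0=(1-\gamma)/(\lambda\gamma)$ we have
\begin{align*}
L_{A_j}\xi=L_{B_j}\eta=0,\qquad L_{A_j}\eta=c_0k_j,\qquad L_{B_j}\xi=-c_0\rho^{1/2}k_j.
\end{align*}
Therefore
\begin{align*}
L_{A_j}=c_{A_j}(\partial_\tau+e_A\partial_\eta),\qquad L_{B_j}=c_{B_j}\partial_\tau,\qquad L_{C_j}=c_{C_j}(\partial_\tau+e_j\partial_\eta)
\end{align*}
with constant coefficients, and $(c_{A_j},c_{B_j},c_{C_j})$ is close to $c_0(1,-1,3)$.

Fix a small $l>0$ and numbers $\mu l<l'<l''<l$. Then fix $o>0$ much smaller than $l'-\mu l$, and put $o_j=(j-2)o$. The model phases are
\begin{align*}
\psi^0_{A_j}=\varsigma h^{-5}k_j(\tfrac12\xi^2+o_j\xi),\qquad\psi^0_{B_j}=-\varsigma\mu\rho^{1/2}h^{-5}k_j(\tfrac12\eta^2+o_j\eta).
\end{align*}
The phase $\psi^0_{B_j}$ of step $n$ is the phase $\psi^0_{A_j}$ of step $n+1$. Moreover
\begin{align}\label{detune}
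L_{C_j}(\psi^0_{A_{j'}}+\psi^0_{A_{j''}}-\psi^0_{B_j})=\varsigma c_0\rho^{1/2}k_j(k_{j'}+k_{j''})h^{-5}(\tau-\tau_j),
\end{align}
where $\tau_j=-\mu o_j-(k_{j'}o_{j'}+k_{j''}o_{j''})/(k_{j'}+k_{j''})$. The ratio $\tau_j/o$ is close to $(2-j)/2$, so the $\tau_j$ are distinct. We write the right side of \eqref{detune} as $\Phi c_{C_j}d_j(\tau)$. Thus $d_j$ is $\varsigma(\tau-\tau_j)/h$ times a positive constant of size one.

Let $\Theta_n(\xi,y)$ be a cutoff with values in $[0,1]$ which equals $1$ on $\{|\xi|\le l',\ |y|\le1+\frac1{n+1}\}$ and is supported in $\{|\xi|\le l'',\ |y|\le1+\frac1n-\frac1{n^3}\}$, each derivative being bounded by a power of $n$. The model intensity is $\Pi_n=\exp(-n^2(1-\Theta_n))$. It is positive, and it is negligible outside $\supp\Theta_n$.

Let $\vk$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
\begin{align*}
\vk_j=\vk\big((\tau-\tau_j)/\sqrt h\big),\qquad Z_j=\partial_\tau+\vk_je_j\partial_\eta.
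\end{align*}
Let $\Sigma_j\subset\mathcal R$ be the union of the integral curves of $Z_j$ through $\{T=\frac74,\ |\eta|\le l,\ |y|\le1+\frac1{n+1}\}$. This is a bent strip: it follows $L_{B_j}$ for $\tau<\tau_j-\sqrt h$ and $L_{C_j}$ for $\tau>\tau_j+\sqrt h$. We take $C_0$ so large that $|\xi|\le C_0-2$ on the strips. The $j$th \emph{layer} is $\Sigma_j\cap\{|\tau-\tau_j|\le2\sqrt h\}$. By our choices, $\Pi_n(\xi,y)=1$ and $|T-1|<\frac1{40}$ on the layers, and $T>\frac{39}{40}$ on the strips.

Functions attached to $A_j$ are defined on $\mathcal R$. Those attached to $B_j$ or $C_j$ are defined on $\Sigma_j$, and terms containing them are omitted elsewhere. Let $\varpi_j$ be a cutoff, constant along $Z_j$, which vanishes near the lateral boundary of $\Sigma_j$ and equals $1$ near the curves through $\{T=\frac74\}\cap\supp\Theta_{n+1}(\eta,y)$.

We write $f\in\cO(h^a)$ if, for all $i$, $\alpha$ and $\epsilon>0$,
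\begin{align*}
|(h\partial_\tau)^i\partial_{\eta,y}^\alpha f|\lesssim h^{a-\epsilon},
\end{align*}
and if on $\{|T-1|\ge\frac1{20}\}$ the same bounds hold with $\partial_\tau$ in place of $h\partial_\tau$. For example, $\log\Pi_n\in\cO(1)$, and we may take $\varpi_j\in\cO(1)$.

Given intensities $I_m>0$ of the nine modes, put
\begin{align*}
R_j=(I_{A_{j'}}I_{A_{j''}}I_{B_j}I_{C_j})^{1/2},\qquad H=\Big(\sum_mI_m\Big)^2-\frac12\sum_mI_m^2-4\varsigma\sum_jR_j,
\end{align*}
and $H_m=\partial H/\partial I_m$. For given real functions $g_m,\vartheta_m$, the \emph{locked system} is
\begin{gather}
L_m\psi_m=\Phi T^2(H_m+g_m),\qquad\psi_{C_j}=\psi_{A_{j'}}+\psi_{A_{j''}}-\psi_{B_j},\label{lock1}\\
(L_m-\vartheta_m)I_m=\begin{cases}S_j,&m=B_j,C_j,\\-S_{j'}-S_{j''},&m=A_j,\end{cases}\label{lock2}
\end{gather}
where $S_j=(1-\vk_j)(L_{C_j}-\vartheta_{C_j})I_{C_j}+\vk_j(L_{B_j}-\vartheta_{B_j})I_{B_j}$. We prescribe the old beams before the collision and the new beams after it:
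\begin{align}\label{data}
\begin{aligned}(I_{A_j},\psi_{A_j})&=(\Pi_n(\xi,y),\psi^0_{A_j})&&\text{at }T=\tfrac7{4\lambda},\\
(I_{B_j},\psi_{B_j})&=(f_*\Pi_{n+1}(\eta,y),\psi^0_{B_j})&&\text{at }T=\tfrac74,\ |\eta|\le l.\end{aligned}
\end{align}

\begin{proposition}[Phase-locked collision]\label{locked}
Let $g_m,\vartheta_m\in\cO(h)$. There exist $I_m>0$ and real $\psi_m$ which satisfy \eqref{lock1}--\eqref{data} up to negligible errors, the equations for $I_m$ being divided by $I_m$. They have the following properties.
\begin{itemize}
\item[(a)] $I_m\lesssim1$, $\log I_m\in\cO(1)$, $\nabla\psi_m\in\cO(h^{-5})$ and $S_j/R_j\in\cO(h^{-2})$. Also $R_j/I_m\in\cO(h^{-1})$ for the four modes occurring in $R_j$.
\item[(b)] At each point of $\Sigma_j$ we can write $\{B_j,C_j\}=\{m,\tilde m\}$ so that
\[h^2\lesssim I_{\tilde m}/(I_mI_{A_{j'}}I_{A_{j''}})\lesssim1.\]
Outside the layer, $m=B_j$ for $\tau<\tau_j$ and $m=C_j$ for $\tau>\tau_j$.
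\item[(c)] $I_{A_j}\sim\Pi_n(\xi,y)$, and along each integral curve of $Z_j$ the quantity $|c_{B_j}|I_{B_j}+c_{C_j}I_{C_j}$ is constant up to a factor $1+o(1)$.
\item[(d)] If $g,\vartheta$ change by $\cO(h^a)$, $a\ge1$, then so do $\log I_m$ and $\psi_m/\Phi$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: new unknowns.} We introduce $F_j,G_j>0$, $X_j\in(0,1)$ and $\alpha_j,\beta_j$ by
\begin{gather*}
|c_{B_j}|I_{B_j}=F_j(1-X_j),\qquad c_{C_j}I_{C_j}=F_jX_j,\qquad c_{A_j}I_{A_j}=G_j-\sum_{i\ne j}F_i(X_i-\vk_i),\\
\psi_{A_j}=\psi^0_{A_j}+\Phi\alpha_j,\qquad\psi_{B_j}=\psi^0_{B_j}+\Phi\Big(\beta_j+\int_{-\infty}^\tau\vk_jd_j\,d\tau\Big).
\end{gather*}
The equations \eqref{lock2} for $B_j$ and $C_j$ are equivalent to
\begin{align}\label{eqF}
Z_j\log F_j=-e_j\big((X_j-\vk_j)\partial_\eta\log F_j+\partial_\eta X_j\big)+\frac{\vartheta_{C_j}X_j}{c_{C_j}}+\frac{\vartheta_{B_j}(1-X_j)}{c_{B_j}}.
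\end{align}
Since $F(X-\vk)=(1-\vk)FX-\vk F(1-X)$, the equation for $A_j$ becomes
\begin{align}\label{eqG}
(\partial_\tau+e_A\partial_\eta)G_j=-\sum_{i\ne j}(\partial_\tau\vk_i)F_i+E_jG_j,
\end{align}
where
\begin{align*}
E_jG_j=\vartheta_{A_j}I_{A_j}+\sum_{i\ne j}\Big(&e_A\partial_\eta[F_i(X_i-\vk_i)]-(1-\vk_i)e_i\partial_\eta(F_iX_i)\\
&+(1-\vk_i)\vartheta_{C_i}I_{C_i}+\vk_i\vartheta_{B_i}I_{B_i}\Big).
\end{align*}

Let $P_m=c_m^{-1}T^2(H_m+g_m)$ and $\hat\alpha_j=\alpha_{j'}+\alpha_{j''}$. For a family $(g_m)$ write
\begin{align*}
\cD_jg=g_{B_j}/c_{B_j}+g_{C_j}/c_{C_j}-g_{A_{j'}}/c_{A_{j'}}-g_{A_{j''}}/c_{A_{j''}}.
\end{align*}
The phase equations of $B_j$ and $C_j$ give two expressions for $\partial_\tau\beta_j$. We replace them by their average with weights $1-\vk_j$, $\vk_j$, and by their difference. Then \eqref{lock1} becomes
\begin{align}
(\partial_\tau+e_A\partial_\eta)\alpha_j&=P_{A_j},\label{eqa}\\
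Z_j\beta_j&=(1-\vk_j)P_{B_j}+\vk_j\big(P_{A_{j'}}+P_{A_{j''}}-P_{C_j}+(e_j-e_A)\partial_\eta\hat\alpha_j\big),\label{eqb}\\
\cD_jH&=z_j:=T^{-2}\big(d_j+(e_j-e_A)\partial_\eta\hat\alpha_j-e_j\partial_\eta\beta_j\big)-\cD_jg.\label{eqX}
\end{align}
The $H_m$, as functions of $(F,G,X)$, extend to $F_j=0$. From now on we replace $F_j$ by $\varpi_jF_j$ in $I_{A_i}$, in $H_m$ and in \eqref{eqG}. This makes all terms smooth across the boundaries of the strips. It causes only negligible errors, since $F_j$ will be negligible where $\varpi_j\ne1$.

The data are $G_j=c_{A_j}\Pi_n$, $\alpha_j=0$ at $T=\frac7{4\lambda}$, and $F_j=|c_{B_j}|f_*\Pi_{n+1}$, $\beta_j=0$ at $T=\frac74$. Let $F^0_j$ be constant along $Z_j$, and let $G^0_j$ solve \eqref{eqG} with $F=F^0$ and $E_j=0$, with these data. We work in the set
\begin{align}\label{set}
\log(F_j/F_j^0),\ \log(G_j/G_j^0)\in\cO(h^{1/2}),\qquad\alpha_j,\beta_j\in\cO(1).
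\end{align}
Along a ray of $A_j$, the function $G^0_j$ changes only in the two layers $i\ne j$, and loses at most $|c_{B_i}|f_*$ in each. Rays which meet a layer start from $G_j^0=c_{A_j}$. Hence $G_j\sim\Pi_n$. Furthermore, in the $j$th layer and for every value of $X_j\in[0,1]$,
\begin{align}\label{range}
1-2f_*\le I_{A_i}\le1
\end{align}
up to an error which is as small as we please, provided $X_k-\vk_k=o(1)$ for $k\ne j$. Finally $z_j-T^{-2}d_j\in\cO(1)$. So outside the $j$th layer, $\varsigma z_j$ has the sign of $\tau-\tau_j$ and $h^{-1/2}\lesssim|z_j|\lesssim h^{-1}$.

\emph{Step 2: the algebraic equation.} Put $\varrho_j=(X_j/(1-X_j))^{1/2}$. We claim that \eqref{eqX} has a solution which is a smooth function of $(\vk,F,G,z)$, with the following bounds. For $\mp\varsigma z_j\ge1$,
\begin{align}\label{symbol}
\varrho_j^{\pm1}=(G_{j'}G_{j''})^{1/2}\,u_j/|z_j|,
\end{align}
where $\log u_j$ is bounded together with all its derivatives under $\partial_\vk$, $\partial_F$, $\partial_G$ and $\langle z_i\rangle\partial_{z_i}$. For $|z_j|\le1$, which occurs only in the layer, the same bounds hold for $\log\varrho_j$.

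Let $J=(I_{A_{j'}}I_{A_{j''}})^{1/2}$. We have
\begin{align*}
\cD_jH=2\varsigma|c_{B_j}c_{C_j}|^{-1/2}J(\varrho_j-\varrho_j^{-1})+\dots,
\end{align*}
where the omitted terms form a linear combination of the $I_m$ and of the $R_i/I_{A_k}$ with $k\ne i$. Consider first a point outside the layers, and substitute \eqref{symbol}. Then $X_i-\vk_i$ and $R_i$ are smooth multiples of $G_{i'}G_{i''}z_i^{-2}$ and $G_{i'}G_{i''}z_i^{-1}$, respectively. Therefore $I_{A_k}/G_k$ and $R_i/I_{A_k}$ are smooth functions of $(u,F,G,1/z)$, up to and including $F=0$ and $G=0$. After division by $z_j$, the equation reads $c/u_j=1$ with a constant $c>0$, up to a smooth term which vanishes when all the $1/z_i$ do. The implicit function theorem gives the claim.

In the $j$th layer all the $G_i$ and $I_{A_i}$ are comparable to one, and $|z_i|\gtrsim h^{-1}$ for $i\ne j$. The same argument applies when $|z_j|$ exceeds a large constant. For the remaining $z_j$, note that at $1/z_i=0$, $i\ne j$, the system is triangular, with a scalar equation for $X=X_j$. In this equation $\varsigma\cD_jH$ tends to $-\infty$ and $+\infty$ at the ends of $(0,1)$. By compactness and the implicit function theorem, it suffices to show that
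\begin{align}\label{mono}
\varsigma\,\partial_X\cD_jH>0.
\end{align}

We check this for the limiting values of the parameters. The inequalities have room to spare, so the computation persists for nearby values. Put $f=F_j/c_0\in[0,f_*]$ and $r=\sqrt{X(1-X)}$. The intensities of $A_{j'},A_{j''},B_j,C_j$ have $X$-derivatives $-f,-f,-f,f/3$. Hence
\begin{align*}
c_0\,\partial_X\cD_jH=\frac{100}9f-\frac{4\varsigma}{\sqrt3}\,(Jr)''.
\end{align*}
The function $J$ is concave. By \eqref{range}, applied with the local value $f$ bounded by $f_*$, we have $J\ge1-2f_*$ and $|J'|\le\frac65f_*$. Also $r'=\frac{1-2X}{2r}$, $r''=-\frac1{4r^3}$, $r\le\frac12$ and $4|1-2X|r^2\le\frac25$. Therefore
\begin{align*}
-(Jr)''\ge\frac{J-\frac25|J'|}{4r^3}\ge2-5f_*.
\end{align*}
If $\varsigma=1$, then $f_*=\frac5{16}<\frac25$, and \eqref{mono} follows. If $\varsigma=-1$, then $f_*=\frac15$, and \eqref{mono} follows from $\frac4{\sqrt3}>\frac{20}9$. This proves the claim.

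\emph{Step 3: iteration.} Write $f\in\cO'(h^a)$ if $f\in\cO(h^{a-1/2})$ everywhere and $f\in\cO(h^a)$ outside the layers. If $Z_jw$ or $(\partial_\tau+e_A\partial_\eta)w$ belongs to $\cO'(h^a)$ and $w$ has zero data, then $w\in\cO(h^a)$. Indeed, $\partial_\eta$ and $\partial_y$ commute with both fields, the data surfaces lie in $\{|T-1|>\frac1{20}\}$, and each integral curve spends time $O(\sqrt h)$ in the layers. The $\tau$-derivatives are then read off from the equation.

The derivatives of $z_j$ occurring in the definition of $\cO$ are bounded by $\langle z_j\rangle h^{-\epsilon}$. By Step 2, outside the layers we have $X_j-\vk_j\in G_{j'}G_{j''}\cO(h)$. There $P_{A_j}$, $(1-\vk_j)P_{B_j}$ and $\vk_jP_{C_j}$ are in $\cO(1)$, and their $z$-derivatives are in $\cO(h)$. In the layers, $X_j$, $P_{A_j}$ and all these $z$-derivatives are in $\cO(1)$, while $(1-\vk_j)P_{B_j}$ and $\vk_jP_{C_j}$ are in $\cO(h^{-1/2})$. Derivatives in $\log F$ and $\log G$ obey the same bounds. Consequently, on the set \eqref{set}:
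\begin{itemize}
\item The right side of \eqref{eqF} and $E_j$ are in $\cO'(h^{1/2})$. They change by $\cO'(h^{a+1/2})$ if $(\log F,\log G,\alpha,\beta)$ changes by $\cO(h^a)$.
\item The terms containing $P_m$ in \eqref{eqa} and \eqref{eqb} are in $\cO'(1)$. They change by $\cO'(h^{a+1/2})$ if $(\log F,\log G)$ changes by $\cO(h^{a+1/2})$ and $(\alpha,\beta)$ by $\cO(h^a)$.
\end{itemize}

Given an element of \eqref{set}, evaluate $E_j$ and the right side of \eqref{eqF} on it. Solve \eqref{eqF} for a new $F$, and then the linear equation \eqref{eqG}, with the new $F$, for a new $G$. The source in \eqref{eqG} acts only on rays where $G_j\sim1$, so we obtain bounds for $\log G_j$. Next evaluate the $P_m$ on the new $F,G$ and the old $\alpha,\beta$. Solve \eqref{eqa}, and then \eqref{eqb} with the new $\hat\alpha_j$. This map preserves \eqref{set} and improves differences by $h^{1/2}$. An asymptotic limit of its iterates is the desired solution. The data for $I_{B_j}$ are attained because $X_j$ is negligible at $T=\frac74$, $|\eta|\le l$.

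Properties (a)--(c) follow from \eqref{set} and \eqref{symbol}. A change of $g,\vartheta$ by $\cO(h^a)$ changes the map by $\cO(h^a)$, which gives (d).
\end{proof}

\section{Approximate blow-up solution}\label{sec_approx}

We now convert the collisions into a solution modulo a negligible force.

\begin{theorem}\label{approx}
For every admissible sequence $(\eps_n)$ there is a tame function $U$ such that $\Box U+N(U)+\cE[U]$ is negligible on $\{v\le\sigma^{-2}\}$. The bounds are uniform in $(\eps_n)$. Moreover, there are sets $V_n\subset\{|x|<-t,\ |t|\sim\lambda^{-n}\}$ with
\begin{align}\label{lower}
\int_{V_n}|U|^5\,dx\,dt\gtrsim\lambda^{-n}M^{11/2}.
\end{align}
\end{theorem}

\begin{proof}
On the $n$th region $\mathcal R$ write $U=\sigma^2\mathcal A_n\phi$. Since $\lambda^2\gamma=\rho^{-1}$, identity \eqref{lens} turns the equation into
\begin{align}\label{scaled}
\mathcal P\phi+\Phi T^2|\phi|^2\phi+\tilde\cE[\phi]=0,\qquad\mathcal P=M^{-1}\partial_T\partial_Y-M^{-3}\Delta_y,
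\end{align}
where $\tilde\cE[\phi]=(\sigma^4\mathcal A_nM^3)^{-1}\cE[U]$. For $m=(k,\omega,\ell)\in\Lambda$ let $\theta_m=M(kY+\omega T)+\varsigma M^2\ell\cdot y$. The phase $\theta_{B_j}$ of step $n$ is the phase $\theta_{A_j}$ of step $n+1$. We have
\begin{align}\label{conj}
e^{-i\theta_m}\mathcal Pe^{i\theta_m}=-MQ(m)+iL_m+M^{-1}\big(\partial_T\partial_Y-2i\varsigma\ell\cdot\nabla_y-M^{-2}\Delta_y\big).
\end{align}

\emph{Step 1: amplitudes.} Given $g,\vartheta\in\cO(h)$, take the solution from Proposition \ref{locked}. Define the angle $\delta_j$ by
\begin{align*}
\sin\delta_j=-S_j/(4\Phi T^2R_j)\in\cO(h^2),\qquad\cos\delta_j+\varsigma\in\cO(h^4).
\end{align*}
Set $a_m=\sqrt{I_m}\,e^{i\psi_m}$ for $m=A_j,B_j$, and $a_{C_j}=\sqrt{I_{C_j}}\,e^{i(\psi_{C_j}-\delta_j)}$. Let $u_m=a_me^{i\theta_m}$ and
\begin{align*}
\phi_0=\sum_j\big(u_{A_j}+\varpi_j(u_{B_j}+u_{C_j})\big).
\end{align*}
The only nontrivial relations $m_1+m_2=m_3+m_4$ between modes are $A_{j'}+A_{j''}=B_j+C_j$. So, up to negligible errors, the coefficient of $e^{i\theta_m}$ in $|\phi_0|^2\phi_0$ is
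\begin{align*}
N_m=\Big(2\sum_{m'}I_{m'}-I_m+2\sum_j\frac{R_j}{I_m}e^{\pm i\delta_j}\Big)a_m.
\end{align*}
The last sum is over those $j$ for which $m$ occurs in $R_j$. The sign is $-$ for the modes $A_i$ and $+$ for the others. Dividing by $a_m$ and separating real and imaginary parts, we see that
\begin{align}\label{amp}
iL_ma_m+\Phi T^2N_m=\mathfrak e_ma_m
\end{align}
holds modulo negligible errors, for given functions $\mathfrak e_m$, provided that
\begin{align}\label{forcing}
\vartheta_m=2\operatorname{Im}\mathfrak e_m,\qquad g_m=2\sum_j\frac{R_j}{I_m}(\cos\delta_j+\varsigma)+\frac{\sum_j\mathbf 1_{m=C_j}L_m\delta_j-\operatorname{Re}\mathfrak e_m}{\Phi T^2}.
\end{align}
We next determine the $\mathfrak e_m$ required by \eqref{scaled}.

\emph{Step 2: monomials.} A \emph{monomial of order $a$} is a finite product of factors $u_m$ and $\bar u_m$, multiplied by a coefficient in $\cO(h^a)$. If a factor belongs to $B_j$ or $C_j$, we require the coefficient to be supported in $\supp\varpi_j$. The \emph{frequency} of the monomial is the corresponding signed sum of modes. We record four facts.

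(i) Once the factor $e^{i\theta}$ of its frequency is removed, differentiating a monomial lowers its order by at most $5$. This follows from Proposition \ref{locked}(a).

(ii) A monomial of order $a$ and frequency zero belongs to $\cO(h^a)$, because the phase of its product of factors is an integer combination of the $\delta_j$. Integration in $Y$ from $\xi=-C_0$ preserves $\cO(h^a)$.

(iii) A nonzero frequency has $k\ne0$ by Lemma \ref{freq}, and $M=h^{-20}$. Repeated integration by parts shows that the $Y$-integral of a monomial of nonzero frequency is, modulo negligible terms, an asymptotic sum of monomials with the same factors.

(iv) If a monomial of order $a$ has a mode $m$ as its frequency, then its quotient by $u_m$ is in $\cO(h^{a-1})$. To see this, fix a point. As generators take the $A_j$ and, for each strip containing the point, the mode called $m$ in Proposition \ref{locked}(b). If a frequency has coordinates $n_e$ with respect to these generators $e$, give it the weight $\prod|a_e|^{|n_e|}$. By (b), the modulus of each factor is at most a constant times its weight, and at least a constant times $h$ times its weight. As $|a_e|\lesssim1$, a product of factors is bounded by a constant times the weight of its frequency. So the product divided by $u_m$ is $O(h^{-1})$. Its logarithm is a linear combination of the $\log I_{m'}$ and $i\delta_j$, which gives the bounds on derivatives.

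Suppose $\phi$ is an asymptotic sum of monomials of charge one and nonnegative order. We apply (i)--(iii) to the iteration for \eqref{profile}, in which integration in $q$ is integration in $Y$. The terms independent of $U$ are explicit functions of $(s,q)$, and are monomials without factors. Changes of variables and physical derivatives cost at most $\lambda^{Cn}$ at each step, which is outweighed by $\Omega^{-1/2}$. Thus $p_\kappa$ and $r_\kappa$ are asymptotic sums of monomials of charge $0$ and $-2$, respectively. Since $\eps_n\le\Omega_n^{-1}$, the term $\tilde\cE[\phi]$ is an asymptotic sum of monomials of charge one and order at least $20$.

\emph{Step 3: solution on one region.} Insert $\phi_0$ in \eqref{scaled}. Whenever the error contains a monomial of order $a$ whose frequency $m$ is not null, add that monomial divided by $MQ(m)$ to $\phi$. By \eqref{conj} this cancels it, and the new errors have order at least $a+15$. We repeat this indefinitely and take an asymptotic sum $\phi$. Only finitely many frequencies occur below any given order, so there are no small divisors. All monomials in $\phi-\phi_0$ have order at least $16$.

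By Lemma \ref{freq}(ii), the frequencies of the remaining errors are modes. Apart from the left side of \eqref{amp}, these errors have order at least $10$. By (iv), the left side of \eqref{scaled} therefore equals
\begin{align*}
\sum_me^{i\theta_m}\big(iL_ma_m+\Phi T^2N_m-\mathfrak e_ma_m\big),\qquad\mathfrak e_m\in\cO(h^9),
\end{align*}
modulo negligible terms.

Each term of $\mathfrak e_m$ is built by products and $Y$-integrals from fixed functions, derivatives of the $\log a_{m'}$, and the products and quotients in (ii) and (iv). Hence
\begin{align}\label{lip}
\text{if $\log I$, $\psi/\Phi$, $\delta$ change by $\cO(h^a)$, $a\ge1$, then $\mathfrak e$ changes by $\cO(h^{a+9})$.}
\end{align}
By \eqref{lip} and Proposition \ref{locked}(a),(d), the right sides of \eqref{forcing} define a map of $(g,\vartheta)\in\cO(h)$ into $\cO(h^2)$ which improves differences by a factor $h$. We take a fixed point modulo negligible errors. The resulting $\phi$ solves \eqref{scaled} on $\mathcal R$ up to a negligible error. It is negligible for $|\xi|\ge C_0-1$ and for $|y|\ge\frac32$, and we cut it off there. Let $U_n=\sigma^2\mathcal A_n\phi$.

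\emph{Step 4: matching.} We claim that $U_n-U_{n+1}$ is negligible on
\begin{align*}
\{1.7\le T\le1.8,\ v\le\sigma^{-2}\},
\end{align*}
where $T$ refers to step $n$. On this set $Y\le o(1)$. The beams $A_j,C_j$ of step $n$ are negligible unless $\xi\ge-l$, which here forces $Y\ge\frac1{10}$. The strips of step $n+1$ do not meet the set. So only the beams $B_j$ of step $n$ and $A_j$ of step $n+1$ matter, and by Proposition \ref{locked}(c) both are negligible outside $\supp\Theta_{n+1}(\eta,y)$.

On that support the two triples have the same phases $\theta$. After normalization they have the same data at $T=\frac74$, by \eqref{data}. They also satisfy the same equations \eqref{amp}, divided by $a_m$, modulo negligible errors. Indeed, the rule in Step 3 is invariant under the rescaling between the steps, and the $Y$-integrals involve only smaller $Y$. Both versions of $\mathfrak e$ are in $\cO(h^9)$. Integrating first the equations for $\log I$ and then those for $\psi/\Phi$ along the rays, we find that these functions agree to order $h^9$. By \eqref{lip} and induction they agree to every order. This proves the claim.

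We join the $U_n$, for large $n$, by a partition of unity in $\sigma$ with transitions in $1.7\le T\le1.8$. The result $U$ has negligible error on $\{v\le\sigma^{-2}\}$. On its support $|y|\le2$ and $|v|\lesssim s$. Its size and the cost of each derivative are at most $\lambda^{3n}$, so $U$ is tame. The sequence $(\eps_n)$ entered only through the bound $\eps_n\le\Omega_n^{-1}$, so all estimates are uniform.

Finally, let $V_n=\{1.7\le T\le1.8,\ |\eta|\le l',\ |y|\le1\}$. On this set $v<0$, $|t|\sim\lambda^{-n}$, $\phi=\sum_ju_{B_j}+o(1)$ and $I_{B_j}=f_*+o(1)$. Integration by parts in $y$ shows that the mean of $|\phi|^2$ is $3f_*+o(1)$. Hence the mean of $|U|^2$ is $\gtrsim\lambda^{2n}M^3$. The space-time volume of $V_n$ is comparable to $\lambda^{-5n}(\lambda\gamma)^n=\lambda^{-6n}M^{-2}$. H\"older's inequality gives \eqref{lower}.
\end{proof}

\section{Finite time blow-up solution}\label{sec_exact}

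In this section we remove the force. The following result, together with \eqref{lower} and the fact that $M$ is a positive power of $\lambda^n$, proves Theorem \ref{main}.

\begin{theorem}\label{exact}
There are an admissible sequence $(\eps_n)$, a number $t_0>0$ and a bounded smooth function $w$ on $\R^{1+5}$ such that, with $U$ from Theorem \ref{approx}, the function $u=U+w$ solves $\Box u+N(u)=0$ on $K$.
\end{theorem}

Let $\|F\|$ be the total mass of the space-time Fourier transform of $F$, normalized so that it is a Banach algebra norm dominating the supremum. Let $\mathcal B=\{|t|,|x|\le\frac12\}$, and let $\zeta$ be a smooth cutoff equal to $1$ on $\mathcal B$ and supported in $\{|t|,|x|\le1\}$.

Define $\cG F$ as the convolution of $\zeta F$ with the backward fundamental solution of $\Box$, the latter truncated smoothly outside $|t|\le3$. Then $\Box\cG F=F$ on $\mathcal B$. The Fourier transform of the truncated kernel is $O(\langle\Xi\rangle^{-1})$, where $\Xi$ is the space-time frequency. This follows from the formula $\sin(t|\nabla|)/|\nabla|$ and one integration by parts in $t$. Since the kernel is supported in $\{s\ge0\}$, the operator $\cG$ preserves support in any half-space $\{s\ge a\}$.

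Given a linear function $\kappa$, we say that $F$ has \emph{carrier $\kappa$ and size $a$} at step $n$ if it is supported in $\{s\sim\lambda^{-n}\}$ and $\|\partial^\alpha(e^{-i\kappa}F)\|\lesssim_\alpha aW^{|\alpha|}$ for all $\alpha$. Under multiplication, carriers add and sizes multiply. By Sobolev embedding, $U$ localized to $s\sim\lambda^{-n}$ has carrier $0$ and size $D$.

\begin{lemma}\label{solvehigh}
Let $F$ have a high carrier $\kappa$ and size $a$. There is a function $\cS F$, depending $\R$-linearly on $F$, which is a sum of two functions with carriers $\pm\kappa$ and size $a\Omega^{-1/2}$, such that on $\mathcal B$ the difference $\cL\cS F-F$ equals $a$ times a negligible function supported in $\{s\sim\lambda^{-n}\}$.
\end{lemma}

\begin{proof}
The Fourier mass of $e^{-i\kappa}\zeta F$ outside $\{|\Xi|\le|\nabla\kappa|/2\}$ is $O(a(W\Omega^{-1/2})^N)$ for every $N$, and similarly for its derivatives. Let $\hat\chi(\lambda^ns)$ be a cutoff equal to $1$ on the support of $F$. Then $\hat\chi\cG F$ has carrier $\kappa$ and size $a\Omega^{-1/2}$. On $\mathcal B$,
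\begin{align*}
\cL(\hat\chi\cG F)=F-(\partial_s\hat\chi)\partial_q\cG F+N'(U)\hat\chi\cG F.
\end{align*}
Since $|\partial_q\kappa|\lesssim W$, the last two terms have carriers $\pm\kappa$ and size $aW^2\Omega^{-1/2}$. We repeat the construction for these terms, using an increasing sequence of cutoffs $\hat\chi$ supported in a fixed compact subset of $(0,\infty)$, and take an asymptotic sum. The estimates are uniform in $F$, so the truncation can be chosen independently of $F$.
\end{proof}

Below we apply $\cS$ term by term to sums of at most $W^C$ terms at each step $n$.

\begin{proof}[Proof of Theorem \ref{exact}]
\emph{Step 1: the auxiliary waves.} Write
\begin{align*}
N(U+w)=N(U)+N'(U)w+N_2(w,w)+N(w),
\end{align*}
where $N_2$ is the symmetric $\R$-bilinear form with $N_2(w,w)=2|w|^2U+w^2\bar U$. Summing over large $n$, define
\begin{align*}
w_0=\zeta\sum_n\eps_n\tilde\chi_n\sum_{\kappa\in\mathcal K_n}e^{i\kappa},\qquad w_1=\zeta\sum_n\eps_n\sum_{\kappa\in\mathcal K_n}\big(e^{i\kappa}p_\kappa+e^{-i\kappa}\bar r_\kappa\big).
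\end{align*}
Then $\cL w_1$ is negligible on $\mathcal B$, and the terms of $w_1-w_0$ have size $W^C\Omega^{-1/2}\eps_n$. By \eqref{defE}, the terms of $N_2(w_1,w_1)$ with carrier zero add up to $\cE[U]$. All its other carriers are high, by Lemma \ref{high}, and so are all cubic combinations. We may therefore set
\begin{align*}
w_2=-\cS\big(N_2(w_1,w_1)-\cE[U]\big),\qquad w_3=-\cS\big(2N_2(w_1,w_2)+N(w_1)\big).
\end{align*}
Neighboring amplitudes $\eps_n$ differ by factors at most $W^C$. So $w_2$ and $w_3$ have sizes $W^C\Omega^{-1/2}\eps_n^2$ and $W^C\Omega^{-1/2}\eps_n^3$.

Let $U_*=U+w_1+w_2+w_3$. In $\Box U_*+N(U_*)$, the terms of degree at most three in $\eps$ add up to $\Box U+N(U)+\cE[U]$ and negligible errors. We multiply the former by a cutoff in $\sigma^2v$ equal to $1$ for $v\le0$, which makes it negligible. Every term of higher degree contains $w_2$ or $w_3$. Thus, in the cone and near its vertex, $\Box U_*+N(U_*)=f$, where
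\begin{align}\label{resid}
\|\partial^\alpha(\chi_nf)\|\lesssim W^C\Omega^{|\alpha|-1/2}\eps_n^4+\text{negligible}.
\end{align}

\emph{Step 2: producing a source.} Let $F$ be supported in $\supp(\chi_n\zeta)$, with $\|F\|\le1$. On $|q|\le\pi$ expand
\begin{align*}
F=\sum_{\nu\in\mathbb Z+1/2}F_\nu(s,x')e^{i\nu q}.
\end{align*}
Since $F$ is supported in $|q|\le\frac12$, we have $\sum_\nu\|F_\nu\|\lesssim1$. Let $f_\nu$ be a smooth projection of $F_\nu$ to frequencies at most $W$. Put
\begin{align*}
F^{lo}=\sum_{|\nu|<W}f_\nu e^{i\nu q},\qquad F^{hi}=\sum_\nu F_\nu e^{i\nu q}-F^{lo}.
\end{align*}
Then $F=\tilde\chi_n^3(F^{lo}+F^{hi})$ on $\mathcal B$. The function $F^{hi}$ has frequencies $\gtrsim W$, and one derivative of $\zeta\tilde\chi_n^3$ costs at most $D$. Hence
\begin{align}\label{hi}
\|\cG(\tilde\chi_n^3F^{hi})\|\lesssim D/W.
\end{align}

To produce the low frequency part, let
\begin{align*}
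v_0=\frac{\tilde\chi_n}{2\eps_n^2}\sum_{|\nu|<W}\bar f_\nu e^{i\pi_\nu}.
\end{align*}
By Lemma \ref{high}, the only terms of $N'(w_0)v_0$ whose carriers are not high come from $w_0^2\bar v_0$ and have carriers $\kappa_\nu^++\kappa_\nu^--\pi_\nu=\nu q$. They add up to $\zeta^2\tilde\chi_n^3F^{lo}$. Also $v_0$ is independent of $q$, so $\Box v_0=-\Delta_{x'}v_0$, and $\cL v_0$ has high carriers and size $W^C\eps_n^{-2}$. Define
\begin{align*}
v_1=v_0-\cS\cL v_0,\qquad v_2=-2\cS N_2(w_1,v_1),\qquad v_3=-\cS\big(N'(w_0)v_0-\zeta^2\tilde\chi_n^3F^{lo}\big),
\end{align*}
and $\mathcal V_nF=v_1+v_2+v_3$. With $\hat w=U_*-U$ we have
\begin{align*}
\Box+N'(U_*)=\cL+2N_2(\hat w,\cdot)+N'(\hat w).
\end{align*}
Apply this operator to $\mathcal V_nF$. The terms of degree $-2$ and $-1$ in $\eps$ cancel, up to the errors in Lemma \ref{solvehigh}. In degree zero we obtain $\tilde\chi_n^3F^{lo}$ on $\mathcal B$, together with
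\begin{align*}
N'(w_1)v_1-N'(w_0)v_0+2N_2(w_2,v_1)+2N_2(w_1,v_2),
\end{align*}
which has size $W^C\Omega^{-1/2}$. The terms of positive degree are smaller, since $\eps_n\le\Omega^{-1}$. Therefore, on $\mathcal B$,
\begin{align}\label{param}
(\Box+N'(U_*))\mathcal V_nF=\tilde\chi_n^3F^{lo}+\mathcal T_nF.
\end{align}
The maps $\mathcal V_n$ and $\mathcal T_n$ are $\R$-linear, their values are supported in $\{s\sim\lambda^{-n}\}$, and
\begin{align}\label{bounds}
\begin{aligned}\|\partial^\alpha\mathcal V_nF\|&\lesssim W^C\Omega^{|\alpha|}\eps_n^{-2}\|F\|,\\
\|\partial^\alpha\mathcal T_nF\|&\lesssim\big(W^C\Omega^{|\alpha|-1/2}+\eps_n^{-2}\cdot\text{negligible}\big)\|F\|.\end{aligned}
\end{align}

\emph{Step 3: choice of the amplitudes.} The negligible terms in \eqref{resid} and \eqref{bounds} are uniform over admissible sequences. For $\alpha=0$ they are thus bounded by a single decreasing negligible sequence $\epsilon_n>0$. Define $\eps_{n+1}=\max(\epsilon_{n+1}^{1/5},\lambda^{-n}\eps_n)$, starting from $\eps_n=\epsilon_n^{1/5}$ at the first index. This sequence is negligible. Replacing it by $\min(\eps_n,\Omega_n^{-1})$ changes finitely many terms and makes it admissible. We fix this sequence. For large $n$ we have $\epsilon_n\le\eps_n^5$, so the negligible terms can be dropped from \eqref{resid} and \eqref{bounds} when $\alpha=0$.

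\emph{Step 4: contraction.} Let $n_1$ be large. We seek $u=U_*+z$, where
\begin{align*}
z=\sum_{n\ge n_1}\mathcal V_nF_n+z^{hi},\qquad z^{hi}=\sum_{n\ge n_1}\cG(\tilde\chi_n^3F_n^{hi}),
\end{align*}
and $F_n$ is supported in $\supp(\chi_n\zeta)$. By \eqref{param}, in the cone and near its vertex we have $\Box u+N(u)=\sum_nF_n+\mathcal N$, with
\begin{align*}
\mathcal N=f+\sum_n\mathcal T_nF_n+N'(U_*)z^{hi}+2|z|^2U_*+z^2\bar U_*+N(z).
\end{align*}
It suffices to solve
\begin{align}\label{fixed}
F_n=-\chi_n\zeta\mathcal N,\qquad n\ge n_1.
\end{align}
Put $b_n=\Omega_n^{-1/4}\eps_n^4$, and consider the unit ball of the norm $\sup_n\|F_n\|/b_n$. We estimate the terms of $\chi_n\zeta\mathcal N$.

By \eqref{resid}, the term $f$ contributes $O(W^C\Omega^{-1/4}b_n)$. By \eqref{bounds}, the second term contributes $O(W^C\Omega^{-1/2}b_n)$.

By the support property of $\cG$, only indices $n'\ge n-2$ in $z^{hi}$ matter on $\supp\chi_n$. For these, $b_{n'}\lesssim\lambda^{8n}b_n\le Db_n$. By \eqref{hi}, the third term contributes
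\begin{align*}
O\Big(D^2\sum_{n'\ge n-2}\frac{D_{n'}}{W_{n'}}b_{n'}\Big)=O(D^4W^{-1}b_n)=O(D^{-1}b_n).
\end{align*}

Finally $\|\tilde\chi_nz\|\lesssim W^C\eps_n^{-2}b_n$. So the quadratic and cubic terms contribute
\begin{align*}
O(W^C\eps_n^{-4}b_n^2)=O(W^C\Omega^{-1/4}b_n).
\end{align*}
The same estimates hold for differences. For large $n_1$ the right side of \eqref{fixed} is therefore a contraction of the unit ball, and \eqref{fixed} has a solution.

\emph{Step 5: smoothness.} Let $\|F\|_k=\sum_{|\alpha|\le k}\|\partial^\alpha F\|$. We show by induction that $\|F_n\|_k=O(e^{-Nn})$ for all $k$ and $N$. This holds for $k=0$, since $(\eps_n)$ is negligible. By \eqref{resid} and \eqref{bounds}, all derivatives of $\chi_nf$, $\mathcal V_nF_n$ and $\mathcal T_nF_n$ are then negligible. If the claim holds for $k$, then
\begin{align*}
\|\cG(\tilde\chi_n^3F_n^{hi})\|_{k+1}\lesssim D^k\|F_n\|_k
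\end{align*}
decays faster than any exponential. Each derivative of $\tilde\chi_nU_*$ grows at most exponentially in $n$. So \eqref{fixed} gives the claim for $k+1$.

It follows that the series defining $w=w_1+w_2+w_3+z$ converge uniformly together with all their derivatives. The function $u=U+w$ is smooth away from the origin. It solves the equation in the part of the cone near the vertex where $s>0$ and $\sum_{n\ge n_1}\chi_n=1$, and by continuity on the generator $s=0$. Since $s\le2|t|$ in the cone, this includes $K$ when $t_0$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.
\bibitem{BC} T. Buckmaster and J. Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$}, arXiv:2410.15619.
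\bibitem{Bulut1} A. Bulut, \emph{Global well-posedness and scattering for the defocusing energy-supercritical cubic nonlinear wave equation}, arXiv:1006.4168.
\bibitem{Bulut2} A. Bulut, \emph{The radial defocusing energy-supercritical cubic nonlinear wave equation in $\R^{1+5}$}, arXiv preprint, April 2011.
\bibitem{Bulut3} A. Bulut, \emph{The defocusing energy-supercritical cubic nonlinear wave equation in dimension five}, arXiv:1112.0629.
\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv preprint, 2023.
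\bibitem{Grillakis} M. Grillakis, \emph{Regularity for the wave equation with a critical nonlinearity}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).
\bibitem{Jorgens} K. J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. 77 (1961).
\bibitem{KM} C. Kenig and F. Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer. J. Math. 133 (2011).
\bibitem{KV} R. Killip and M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, arXiv:1001.1761.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).
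\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).
\bibitem{PoratArie} G. Porat and A. Arie, \emph{Efficient, broadband and robust frequency conversion by fully nonlinear adiabatic three wave mixing}, arXiv:1302.3964.
\bibitem{Rosenbluth} M. N. Rosenbluth, \emph{Parametric instabilities in inhomogeneous media}, Phys. Rev. Lett. 29 (1972).
\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.
\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.
\bibitem{ShatahStruwe} J. Shatah and M. Struwe, \emph{Regularity results for nonlinear wave equations}, Ann. of Math. 138 (1993).
\bibitem{Tao} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear wave system}, arXiv:1602.08059.
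\end{thebibliography}
\end{document}
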